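\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Aff}{\mathbf A}
\newcommand{\Pro}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{On the Nisnevich conjecture in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be a regular local ring of mixed characteristic and $r$ a regular
parameter such that $R$ and $R/rR$ are unramified. Let $G$ be a reductive
$R$-group scheme which is totally isotropic modulo $r$. We prove that a
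$G$-torsor over $R[1/r]$ is trivial if it is trivial over the fraction field.
This is the unramified case of a conjecture of Nisnevich, and for $GL_n$ it
answers a question of Quillen in that case.

The same is proved for local rings geometrically regular over a discrete
valuation ring, with $r$ replaced by any polynomial in one coordinate. For
vector bundles and for split simply connected groups we allow any number of
parameters, which answers a question of Rao in the unramified case.
\end{abstract}

\section{Introduction}
The Grothendieck--Serre conjecture predicts that generically trivial torsors
under a reductive group scheme $G$ over a regular local ring $(R,\mathfrak m)$
are trivial. For unramified $R$ of mixed characteristic it was proved by
I.~Panin \cite{Pa} when $G=SL_{1,D}$, and recently by F.~Liu \cite{Liu} for
all $G$.

Y.~Nisnevich \cite{Ni} conjectured that the same holds over $R[1/r]$ for every
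$r\in\mathfrak m\setminus\mathfrak m^2$. A counterexample of R.~Fedorov \cite{F}
shows that some isotropy is needed, and one now assumes that $G$ is totally
isotropic over $R/rR$, see \cite{C3}. The ring $R[1/r]$ is usually not
semi-local, so the assertion is nontrivial even for $GL_n$. In that case it is
D.~Quillen's question \cite{Qu} whether finitely generated projective
$R[1/r]$-modules are free. R.~Rao \cite{Ra} asked the same for
$R[1/r_1\cdots r_t]$, where $r_1,\dots,r_t$ is part of a regular system of
parameters.

We prove the Nisnevich conjecture when $R$ and $R/rR$ are unramified
(Theorem~\ref{thm1}), and also in some ramified cases (Theorem~\ref{thm2}).
We answer the unramified case of Rao's question in Theorem~\ref{thm3}. We do not
settle the Nisnevich conjecture when $R$ or $R/rR$ is an arbitrary ramified
ring, nor the ramified Grothendieck--Serre conjecture.

The proof of Theorem~\ref{thm2} goes as follows. By Popescu's theorem we may
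take $R$ to be a local ring of a smooth scheme $X$ over a discrete valuation
ring. Following K.~\v{C}esnavi\v{c}ius and R.~Fedorov \cite{CF}, we connect the
torsor to the trivial one by a family defined away from a subset
$\Sigma\subset X$ of codimension two. Next we fibre $X$ into curves so that
$\Sigma$ is finite over the base. Our torsor is not defined along the divisor
$r=0$, so this divisor must come from the base of the fibration. The
presentation lemma \cite[Proposition 4.1]{C1} used in \cite{Pa} does not give
this, and we replace it by Proposition~\ref{presentation}. Finally, a two-sided
form of Liu's dilation argument turns the family into a torsor over
$\Pro^1_{R[1/r]}$. For Theorem~\ref{thm3} we combine the same geometry with
F.~Morel's theory \cite{Mo2}, applied separately to the generic and the special
fibre.

The earlier results known to us are these.

\smallskip $\bullet$ For $GL_n$ the conjecture was proved in dimension at most
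three by O.~Gabber \cite{Ga}. Dimension four is the subject of Y.~Li's recent
preprint \cite{Li}.

\smallskip $\bullet$ For $GL_n$ and rings containing a field it is due to
S.~Bhatwadekar and R.~Rao \cite{BR} and to D.~Popescu \cite{Po}. Partial
results for several parameters are in \cite{Ra}.

\smallskip $\bullet$ Quasi-split groups over two-dimensional rings with infinite
residue field were treated in \cite{Ni}.

\smallskip $\bullet$ For rings containing a field the conjecture was proved by
R.~Fedorov \cite{F} and, in the form stated above, by K.~\v{C}esnavi\v{c}ius
\cite{C3}.

\smallskip $\bullet$ In mixed characteristic, N.~Guo and F.~Liu \cite{GL1}
proved variants in which $r$ comes from the base ring and $G$ satisfies further
restrictions.

\smallskip
These problems are surveyed in \cite{C2}.

\section{Agreements}\label{agreements}
A regular local ring $(R,\mathfrak m)$ is \emph{unramified} if it contains a
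field or its residue characteristic does not lie in $\mathfrak m^2$. A
Noetherian algebra is \emph{geometrically regular} over its base if it is flat
with geometrically regular fibres. By Popescu's theorem \cite[07GC]{SP} it is
then a filtered colimit of smooth algebras.

A reductive group scheme $G$ is \emph{totally isotropic} if it has a parabolic
subgroup whose image in every simple factor of every geometric fibre of
$G^{ad}$ is a proper subgroup.

We fix the following notation.

\smallskip\noindent
$A$ is a d.v.r.\ whose residue field $k$ has characteristic $p>0$;\\
$X$ is an irreducible smooth affine $A$-scheme of relative dimension $d\geq1$;\\
$x=x_1,x_2,\dots,x_d$ are functions on $X$ whose differentials form a basis of
$\Omega_{X/A}$;\\
$v$ is a closed point of $X_k$, with residue field $\kappa$;\\
$\cO=\cO_{X,v}$ and $U=\Spec\cO$;\\
$F\in A[T]$ is a nonzero polynomial such that $f=F(x)$ vanishes at $v$.

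\smallskip\noindent
A subscript $f$ denotes the locus where $f$ is invertible. To \emph{shrink} $X$
means to replace it by an affine neighbourhood of $v$.

We use the following known results, in which $G$ is reductive.
\begin{itemize}
\item[(K1)] \cite[Theorem 1.2]{Liu}. Over a semi-local ring which is
geometrically regular over a Dedekind ring, generically trivial $G$-torsors are
trivial.

\item[(K2)] \cite[Th\'eor\`eme 6.13]{CTS}. If $G$ is defined over a
two-dimensional regular local ring, then every $G$-torsor over the punctured
spectrum extends to the whole spectrum.

\item[(K3)] \cite[Theorem 4.2]{CF}. Let $G$ be totally isotropic over a ring
$S$. A $G$-torsor over $\Pro^1_S$ which is trivial along $\infty$ is trivial
over $\Aff^1_S$.

\item[(K4)] \cite[\S6.2]{C2}, extending \cite[Proposition 5.1]{PSV}. Let $S$ be
a regular semi-local domain, $I$ a proper ideal, and $G_1,G_2$ reductive
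$S$-groups with an isomorphism modulo $I$. There are a finite \'etale
$S$-algebra $S'$, an $S$-homomorphism $S'\to S/I$, and an isomorphism
$G_{1,S'}\cong G_{2,S'}$ which induces the given one.

\item[(K5)] $G$-torsors can be patched along elementary Nisnevich squares, and
along fibre products of rings $S_1\times_{S_0}S_2$ with $S_1\to S_0$ surjective.
For the second assertion see \cite[\S3]{Liu}.
\end{itemize}

\section{Main results}
\begin{thm}\label{thm1}
Let $(R,\mathfrak m)$ be a regular local ring of mixed characteristic and let
$r\in\mathfrak m\setminus\mathfrak m^2$. Assume that $R$ and $R/rR$ are
unramified. Let $G$ be a reductive $R$-group scheme which is totally isotropic
over $R/rR$. Then every generically trivial $G$-torsor over $R[1/r]$ is trivial.
\end{thm}

This follows from a more general statement.

\begin{thm}\label{thm2}
Let $A\to(R,\mathfrak m)$ be a local homomorphism with $R$ geometrically regular
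over $A$. Let $x\in R$ be such that $dx\neq0$ in
$\Omega_{R/A}\otimes_RR/\mathfrak m$, and let $f=F(x)$ for a nonzero
$F\in A[T]$. Let $G$ be a reductive $R$-group scheme which is totally isotropic
over $R/fR$. Then every generically trivial $G$-torsor over $R[1/f]$ is trivial.
\end{thm}

\begin{cor}
Let $R$ and $f$ be as in Theorem~\ref{thm2}, and let $K$ be the fraction field
of $R$.
\begin{itemize}
\item[(a)] Every finitely generated projective $R[1/f]$-module is free.
\item[(b)] Let $D$ be an Azumaya $R$-algebra. A unit $c$ of $R[1/f]$ which is a
reduced norm from $D\otimes_RK$ is the reduced norm of an element of
$GL_2(D[1/f])$.
\end{itemize}
\end{cor}

\begin{rem}
Part (a) is the case $G=GL_n$. For (b), the equation $Nrd=c$ in $GL_2(D)$
defines a torsor under the totally isotropic group $SL_{1,M_2(D)}$.

In Theorem~\ref{thm2} the ring $A$ may be ramified, and $R/fR$ may be ramified
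or singular. For example, one may take $R=\mathbb Z_p[[x,t_1,\dots,t_n]]$ and let
$f$ be an Eisenstein polynomial in $x$.
\end{rem}

\begin{thm}\label{thm3}
Let $r_1,\dots,r_t$ be part of a regular system of parameters of a regular local
ring $R$. If $R$ has mixed characteristic $(0,p)$, assume either that $r_1=p$ or
that $p,r_1,\dots,r_t$ is part of a regular system of parameters. Let $G$ be a
split semisimple simply connected group. Then every generically trivial
$G$-torsor over $R[1/r_1\cdots r_t]$ is trivial, and every finitely generated
projective $R[1/r_1\cdots r_t]$-module is free.
\end{thm}

\section{A geometric presentation compatible with a divisor}
For a function $x'$ on $X$, write $X(x')$ for the fibre of
$x'\colon X\to\Aff^1_A$ through $v$. If $dx'=dx$ on $X_k$, this fibre is a
closed subscheme of $X_k$ of pure dimension $d-1$. Its generic points then have
codimension two in $X$.

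\begin{prop}\label{presentation}
Let $d\geq2$. Let $\Sigma\subset X$ be a closed subset of codimension at least
$2$ having no irreducible component in $V(f)$. There is a function $x'$ on $X$,
equal to $x$ if $\Sigma$ is empty, with the following properties.
\begin{itemize}
\item[(a)] $dx'=dx$ on $X_k$, and $F(x')=f\varepsilon$ for a function
$\varepsilon$ on $X$ with $\varepsilon(v)\neq0$.
\item[(b)] $\Sigma$ contains no generic point of $X(x')$.
\item[(c)] Let $Z\subset X$ be a closed subset containing no generic point of
$X(x')$. Then there is a morphism
$q=(x',q_2,\dots,q_{d-1})\colon X\to\Aff^{d-1}_A$, smooth at all points of
$X_k$, such that $q|_\Sigma$ is finite and $Z\cap q^{-1}(q(v))$ is a finite set.
\end{itemize}
\end{prop}

We secure smoothness by adding $p$-th powers to the coordinates, a device used
for instance in \cite{Ke}.

\begin{proof}
Embed $X$ as a closed subscheme of $\Aff^N_A\subset\Pro^N_A$, with homogeneous
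coordinates $T_0,\dots,T_N$, so that $x_i=T_i/T_0$ for $i\leq d$. For a closed
subset $Y\subset X$, let $\bar Y$ be its closure in $\Pro^N_A$ and put
$$\partial Y=\bar Y_k\cap\{T_0=0\}.$$
For a form $\Phi\in A[T_0,\dots,T_N]$ of degree $n>0$ put
$\Phi^\flat=\Phi/T_0^n$. We need two observations.

First, if $Y$ has codimension at least $c$ in $X$, then
$\dim\partial Y\leq d-c$. Indeed, let $Y$ be irreducible. If $Y\subset X_k$,
then $\dim Y\leq d-c+1$. Otherwise the fibres of $\bar Y$ over $A$ have
dimension at most $d-c$.

Second, if forms $\Phi_1,\dots,\Phi_m$ of positive degrees have no common zero
on $\partial Y$, then $(\Phi_i^\flat)\colon Y\to\Aff^m_A$ is finite. To see
this we may replace the forms by powers having a common degree $n$. The common
zero locus of $T_0^n,\Phi_1,\dots,\Phi_m$ on $\bar Y$ is proper over $A$ and has
empty special fibre, so it is empty. Hence these forms define a morphism
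$\bar Y\to\Pro^m_A$, under which the preimage of $\Aff^m_A$ is $Y$. Thus
$Y\to\Aff^m_A$ is proper and affine.

For a form $\Phi$ of degree $n>0$ put $\Phi^{[i]}=\Phi^p+T_iT_0^{pn-1}$. This
form has the same zeros as $\Phi$ on $\{T_0=0\}$, and
$(\Phi^{[i]})^\flat=x_i+(\Phi^\flat)^p$.

The set $\Delta=\Sigma\cap V(f)$ has codimension at least $3$, so
$\dim\partial\Delta\leq d-3$, while $\dim\partial\Sigma\leq d-2$. By homogeneous
prime avoidance there is a form $\Phi_1$ of positive degree which vanishes on
$\bar\Delta$ and does not vanish identically on any $(d-2)$-dimensional
component of $\partial\Sigma$. Then
$$\Gamma=\partial\Sigma\cap V(\Phi_1)\quad\text{satisfies}\quad\dim\Gamma\leq d-3.$$
The function $\Phi_1^\flat$ vanishes on $\Delta$. After replacing $\Phi_1$ by a
power, there is therefore a function $g$ on $X$ with $\Phi_1^\flat=fg$ on the
reduced scheme $\Sigma$. If $\Sigma$ is empty we take $g=0$. Put
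$$x'=x+(fg)^p .$$
Then $x'=(\Phi_1^{[1]})^\flat$ on $\Sigma$.

(a) Clearly $dx'=dx$ on $X_k$. Moreover $F(x')\equiv f\pmod{f^p}$, and $f(v)=0$.

(b) Suppose that $\Sigma$ contains an irreducible component $Y$ of $X(x')$. On
$Y$ the function $x'$ is a root of a monic polynomial over $k$. Homogenizing
this relation shows that $\Phi_1$ vanishes on $\partial Y$, so
$\partial Y\subset\Gamma$. But $Y$ is affine of dimension $d-1\geq1$, so
$\partial Y$ is nonempty of dimension $d-2$. This is a contradiction.

(c) The set $Z'=Z\cap X(x')$ has codimension at least $3$ in $X$. Hence
$\Gamma\cup\partial Z'$ has dimension at most $d-3$, and we can choose forms
$\Phi_2,\dots,\Phi_{d-1}$ of positive degrees with no common zero on it. Put
$q_i=(\Phi_i^{[i]})^\flat$. On $X_k$ we have $dq_i=dx_i$, so $q$ is smooth at
all points of $X_k$. By the second observation, $q|_\Sigma$ and
$(q_2,\dots,q_{d-1})|_{Z'}$ are finite. Since $Z\cap q^{-1}(q(v))$ lies in $Z'$,
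it is a finite set.
\end{proof}

The next proposition passes from such a presentation to the projective line. It
is a variant of the constructions in \cite[\S6]{C1} and \cite[\S2]{CF}. The
treatment of finite residue fields goes back to I.~Panin.

\begin{prop}\label{line}
Let $\Sigma\subset Z\subset X$ be closed subsets, and let
$q\colon X\to\Aff^{d-1}_A$ be smooth at all points of $X_k$. Assume that
$q|_\Sigma$ is finite and that $Z\cap q^{-1}(q(v))$ is a finite set. Let $G$ be a
reductive $X$-group. Then there are
\begin{itemize}
\item a $U$-finite closed subscheme $Z_1\subset\Aff^1_U$, and disjoint closed
subsets $\Sigma_1,B\subset Z_1$ with $\Sigma_1$ containing the zero section;
\item an \'etale morphism $\psi\colon C\to V:=\Pro^1_U\setminus B$, and a lift
$\sigma\colon U\to C$ of the zero section;
\item a morphism $\rho\colon C\to X$ over $\Aff^{d-1}_A$ such that $\rho\sigma$
is the canonical map $U\to X$;
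\item an isomorphism $\rho^*G\cong G_U\times_UC$ which is the identity along
$\sigma$,
\end{itemize}
such that $\psi^{-1}(Z_1)\to Z_1\setminus B$ is an isomorphism and, as sets,
$$\rho^{-1}(Z)\subset\psi^{-1}(Z_1),\qquad
\rho^{-1}(\Sigma)\subset\psi^{-1}(\Sigma_1).$$
\end{prop}

\begin{proof}
The projection $X\times_{\Aff^{d-1}_A}U\to U$ is smooth along its closed fibre.
Let $C$ be the connected component of its smooth locus which contains the
diagonal section $\sigma$, and let $\rho$ be the projection to $X$. Put
$$\Sigma_C=\rho^{-1}(\Sigma)\cup\sigma(U),\qquad Z_C=\rho^{-1}(Z)\cup\sigma(U).$$
Then $\Sigma_C$ is finite over $U$, and the closed fibre of $Z_C$ is finite.

We shall repeatedly replace $C$ by a finite \'etale cover of an affine
neighbourhood of $\Sigma_C$ to which $\sigma$ lifts, and replace $\Sigma_C$ and
$Z_C$ by their preimages. This preserves both properties. Note that an open set
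containing the closed points of $\Sigma_C$ contains $\Sigma_C$. Let $\cS$ be the
semi-local ring of $C$ at these closed points $z_0=\sigma(v),z_1,\dots,z_m$.

\emph{Step 1.} Apply (K4) to $\cS$ and the ideal of $\sigma$. After spreading
out, we may assume that $C$ is affine and that the required isomorphism of
group schemes exists.

\emph{Step 2.} Let $N$ be the first infinitesimal neighbourhood of
$\{z_0,\dots,z_m\}$ in the smooth $\kappa$-curve $C_v$. We arrange that $N$ has
a closed embedding into $\Aff^1_\kappa$ which sends $z_0$ to $0$ and avoids $1$.

Over $\bar\kappa$ the scheme $N$ is a disjoint union of schemes
$\Spec\bar\kappa[t]/(t^n)$. So the embeddings in question form a nonempty open
subscheme of the affine space of functions on $N$ vanishing at $z_0$. This
suffices if $\kappa$ is infinite.

If $\kappa$ is finite, take $n$ large. By the Chinese remainder theorem there is
a monic $h\in\cS[t]$ of degree $n+1$ which is irreducible at $z_1,\dots,z_m$ and
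restricts along $\sigma$ to $th_0$, where $h_0$ is irreducible over $\kappa$.
The algebra $\cS[t]/(h)$ is finite \'etale over $\cS$, and $\sigma$ lifts to it
by $t=0$. Apart from the closed point of this lift it has $m+1$ closed points,
each of degree at least $n$ over $\kappa$. For large $n$ their residue fields
have generators $\alpha_j$ with distinct minimal polynomials. The first
infinitesimal neighbourhood of such a point has coordinate ring
$\kappa(\alpha_j)[\epsilon]/(\epsilon^2)$, which is generated by
$\alpha_j+\epsilon$. So the embedding exists after passing to this cover.

\emph{Step 3.} Shrink $C$ so that $Z_C$ is quasi-finite over $U$ and has the
same closed fibre as $\Sigma_C$. Give $Z_C$ a scheme structure containing $N$.
By Zariski's main theorem, $Z_C$ is open in a finite $U$-scheme $\tilde Z$.

Lift the embedding of $N$ to a function $g_0$ on $C$. Subtracting $\sigma^*g_0$,
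which lies in the maximal ideal of $\cO$, we may assume that $g_0$ vanishes along
$\sigma$. The scheme $N\cup\sigma(U)$ is finite over $U$, hence closed in
$\tilde Z$. Choose a function $\tilde g$ on $\tilde Z$ which equals $g_0$ on this
subscheme and equals $1$ at the remaining closed points of $\tilde Z$. Lift
$\tilde g|_{Z_C}$ to a function on $C$. This gives a morphism
$\psi\colon C\to\Aff^1_U$ with $\psi\sigma=0$. Since $\psi$ embeds $N$, its
\'etale locus $C^\circ$ contains all the $z_j$.

Let $Z_1$ be the scheme-theoretic image of the finite morphism
$\tilde g\colon\tilde Z\to\Aff^1_U$. The fibre of $\tilde g$ over $\psi(z_j)$ is
the reduced point $z_j$, and the residue field extension is trivial. By
Nakayama's lemma, $\tilde g$ is a closed immersion over an open neighbourhood $W$
of the points $\psi(z_j)$. Shrink $W$ so that
$\tilde g^{-1}(W)\subset Z_C\cap C^\circ$.

Now $\tilde g^{-1}(W)$ is a section of the separated \'etale morphism
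$C^\circ\cap\psi^{-1}(Z_1\cap W)\to Z_1\cap W$. So it is open and closed in the
source. Remove its complement in the source from $C^\circ\cap\psi^{-1}(W)$, and
take the result as the new $C$. It still contains $\Sigma_C$, and $\psi$
identifies $\psi^{-1}(Z_1)=Z_C\cap C$ with $Z_1\cap W$. It remains to put
$\Sigma_1=\psi(\Sigma_C)$ and $B=Z_1\setminus W$.
\end{proof}

\begin{rem}\label{patch}
The morphisms $\psi$ and $V\setminus Z_1\to V$ form an elementary Nisnevich
square. Let $T$ be a $V$-scheme. By (K5), a $G_U$-torsor over $C\times_VT$ with
a trivialization away from $Z_1$ descends to a $G_U$-torsor over $T$ with a
trivialization away from $Z_1$. This descent commutes with base change in $T$.

If the first coordinate of $q$ is $x$, then $\rho^*f$ coincides with the function
$f$ coming from $U$. Hence $\rho^{-1}(X_f)=\psi^{-1}(V_f)$. The same holds for
$x'$ and $F(x')$.
\end{rem}

\section{Proof of Theorem \ref{thm2}}
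We begin with the geometric case. The notation is that of
Section~\ref{agreements}.

\begin{thm}\label{geom}
Let $G$ be a totally isotropic reductive $X$-group and $P$ a generically trivial
$G$-torsor over $X_f$. Then $P$ is trivial over $U_f$.
\end{thm}

\begin{prop}\label{family}
Let $G$ and $P$ be as in Theorem~\ref{geom}, and let $d\geq2$. After shrinking
$X$, there are a closed subset $\Sigma\subset X$ of codimension at least $2$,
with no irreducible component in $V(f)$, and a generically trivial $G$-torsor
$\cE$ over $(X\setminus\Sigma)_f\times\Aff^1$, such that $\cE|_{s=0}$ is trivial
and $\cE|_{s=1}\cong P|_{(X\setminus\Sigma)_f}$. Here $s$ is the coordinate on
$\Aff^1$.
\end{prop}

We need two lemmas. The first is standard.

\begin{lem}\label{extend}
Let $G$ be a reductive group over an integral regular Noetherian scheme $Y$. A
generically trivial $G$-torsor over a nonempty open subset of $Y$ extends to an
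open subset whose complement has codimension at least $3$.
\end{lem}

\begin{proof}
Extend the torsor to an open subset $Y'$ beyond which it does not extend. Suppose
that $Y\setminus Y'$ has a generic point $y$ of codimension at most $2$. The
torsor is defined on the punctured spectrum of $\cO_{Y,y}$. It extends to
$\cO_{Y,y}$, by generic triviality in codimension one and by (K2) in codimension
two. Spreading out and gluing extends it to a neighbourhood of $y$, which is a
contradiction.
\end{proof}

The second is a two-sided form of the dilation lemma of \cite[\S3]{Liu}, whose
idea comes from \cite{Qu}.

\begin{lem}\label{glue}
Let $G$ be a reductive group over a ring $S$, and let $a,b\in S$ with $a+b=1$.
Let $P_0$, $P_1$ and $\cE$ be $G$-torsors over $S_a$, $S_b$ and $S_{ab}[s]$
respectively. Assume that $\cE|_{s=i}\cong P_i|_{S_{ab}}$ for $i=0,1$. Then there
are $\varphi\in S$ and a $G$-torsor $\cF$ over $S$ such that
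$$\cF|_{S_{ab}}\cong\cE|_{s=\varphi},\qquad\cF|_{S/aS}\cong P_1|_{S/aS}.$$
\end{lem}

\begin{proof}
Let $\Lambda=S_{ab}[s]\times_{S_{ab}}S_b$, where the first map is $s\mapsto1$.
By (K5), $\cE$ and $P_1$ patch to a torsor over $\Lambda$. We have
$$\Lambda=\varinjlim_m S_b[w_m],\qquad w_m=a^{-m}(s-1),$$
with transition maps $w_m\mapsto aw_{m+1}$. So for all large $m$ this torsor
comes from a torsor $\cF_1$ over $S_b[w]$, where $w=w_m$. It satisfies
$$\cF_1|_{w=0}\cong P_1,\qquad\cF_1|_{S_{ab}[w]}\cong\cE|_{s=1+a^mw}.$$
In the same way, for all large $m$ there is a torsor $\cF_0$ over $S_a[w]$ with
$\cF_0|_{S_{ab}[w]}\cong\cE|_{s=b^mw}$.

Since $a$ and $b$ generate the unit ideal, there are $c_0,c_1\in S$ with
$1+a^{m+1}c_1=b^mc_0$. Call this element $\varphi$. The torsors
$\cF_1|_{w=ac_1}$ over $S_b$ and $\cF_0|_{w=c_0}$ over $S_a$ both restrict to
$\cE|_{s=\varphi}$ over $S_{ab}$. They glue to a torsor $\cF$ over $S$. Modulo
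$a$ it agrees with $\cF_1|_{w=0}$.
\end{proof}

\begin{proof}[Reducing Theorem \ref{geom} to Proposition \ref{family}]
If $d=1$, then $\dim U=2$. So $P|_{U_f}$ extends to $U$ by Lemma~\ref{extend},
and it is trivial by (K1).

Let $d\geq2$, and take $\Sigma$ and $\cE$ from Proposition~\ref{family}. Choose
$x'$ by Proposition~\ref{presentation} and put $f'=F(x')$. Then
$X_{f'}\subset X_f$ and $U_{f'}=U_f$.

\emph{Step 1: trivializing the family.} Let $\cS$ be the semi-local ring of $X$
at the generic points of $X(x')$. It has dimension two, and $f'$ lies in all its
maximal ideals. So $L=\cS[1/f']$ is regular of dimension at most one. By
Proposition~\ref{presentation}(b), the torsor $\cE$ is defined over $\Aff^1_L$.
It extends to $\Pro^1_L$ by Lemma~\ref{extend}. The extension is trivial along
$s=0$, so by (K3) it is trivial away from $s=0$, and in particular along
$s=\infty$. Applying (K3) again, we see that $\cE$ is trivial over $\Aff^1_L$.

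Spreading out, we get a closed subset $Z\supset\Sigma$ of $X$ which contains no
generic point of $X(x')$, and a trivialization $\tau$ of $\cE$ over
$(X\setminus Z)_{f'}\times\Aff^1$. Multiplying $\tau$ by an element of
$G((X\setminus Z)_{f'})$, we may assume that $\tau|_{s=0}$ extends to a
trivialization of $\cE|_{s=0}$ over $(X\setminus\Sigma)_{f'}$. We trivialize $P$
over $(X\setminus Z)_{f'}$ by $\tau|_{s=1}$.

\emph{Step 2: passing to the line.} Choose $q$ by
Proposition~\ref{presentation}(c), and apply Proposition~\ref{line}. Pull back
$P$ and $\cE$ along $\rho$, together with their trivializations, and descend them
by Remark~\ref{patch}. Since $V_{f'}=V_f$, we obtain $G_U$-torsors $P'$ over
$V_f$ and $\cE'$ over $(V\setminus\Sigma_1)_f\times\Aff^1$ with these properties:
\begin{itemize}
\item the restriction of $P'$ to the zero section is $P|_{U_f}$;
\item $\cE'|_{s=0}$ is trivial, and $\cE'|_{s=1}$ is the restriction of $P'$;
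\item $\cE'$ is trivial away from $Z_1$.
\end{itemize}

\emph{Step 3: removing $B$.} Let $u$ be the coordinate on $\Aff^1_U$, and let
$h\in\cO[u]$ be a monic polynomial vanishing on $Z_1$. Choose $a\in\cO[u]$ which
equals $0$ on $\Sigma_1$ and $1$ on $B$. Adding $u^nh$ with $n$ large, we may
assume that $a$ is monic of positive degree. Put $b=1-a$ and $S=\cO_f[u]$.

The torsor $P'$ is defined over $S_b$, and $\cE'$ is defined over $S_{ab}[s]$.
Apply Lemma~\ref{glue} to them, with $P_0$ trivial. The resulting torsor $\cF$
over $S$ is trivial over $S_{abh}$, because $\cE'$ is trivial away from $Z_1$.
Since $a(0)=0$, we also have $\cF|_{u=0}\cong P|_{U_f}$.

The leading coefficient of $abh$ is a unit. Hence $\cF$ glues with the trivial
torsor over $\Pro^1_{U_f}\setminus V(abh)$ to a torsor over $\Pro^1_{U_f}$ which
is trivial along $\infty$. By (K3), $\cF$ is trivial. Therefore $P|_{U_f}$ is
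trivial.
\end{proof}

\begin{proof}[Proof of Proposition \ref{family}]
We adapt the construction of \cite[Proposition 2.8]{CF}. Let $\cS$ be the
semi-local ring of $X$ at the generic points of $X(x)$. It has dimension two, so
$P|_{\cS[1/f]}$ extends to $\cS$ by Lemma~\ref{extend} and is trivial by (K1).
Thus $P$ is trivial over $(X\setminus Z)_f$ for a closed subset $Z$ containing no
generic point of $X(x)$.

Apply Propositions~\ref{presentation} and \ref{line} to this $Z$, with the empty
set in place of $\Sigma$. By Remark~\ref{patch}, $\rho^*P$ descends to a torsor
$Q$ over $(\Pro^1_U\setminus B)_f$. This torsor restricts to $P|_{U_f}$ along
$0$. It is trivial away from $Z_1$, and in particular along $\infty$.

By Lemma~\ref{extend}, $Q$ extends to $\Pro^1_{U_f}\setminus B'$, where
$B'\subset B_f$ is closed of codimension at least $3$ in $\Pro^1_{U_f}$. The
image $\Sigma^\circ$ of $B'$ in $U_f$ is closed of codimension at least $2$.
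Choose the coordinate $s=1/(1-u)$ on $\Pro^1$, so that $u=\infty$ becomes $s=0$
and $u=0$ becomes $s=1$. Then $Q$ restricts to a generically trivial torsor over
$(U_f\setminus\Sigma^\circ)\times\Aff^1$ with the required fibres at $s=0$ and
$s=1$.

Let $\Sigma$ be the closure of $\Sigma^\circ$ in $X$. Its generic points lie in
$U_f$, so it has codimension at least $2$ and has no component in $V(f)$. After
shrinking $X$, the torsor and the identifications of its two fibres spread out
over $(X\setminus\Sigma)_f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $P$ be the torsor. If $f$ is a unit, use (K1). So let $f\in\mathfrak m$.

By Popescu's theorem, $R$ is a filtered colimit of local rings of smooth
$A$-schemes at points of their special fibres. The element $x$, the group $G$, its
parabolic subgroup modulo $f$, the torsor $P$, and a trivialization of $P$ over a
nonempty principal open set all descend to one of these rings. There $dx$ is
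nonzero at the closed point, because its image in
$\Omega_{R/A}\otimes R/\mathfrak m$ is nonzero. Spread these data out to a smooth
affine $A$-scheme, and specialize the given point to a closed point. This reduces
us to the case $R=\cO$ of Section~\ref{agreements}.

The scheme of parabolic subgroups of $G$ is smooth over $\cO$. The given point of
it over the local ring $\cO/f\cO$ lies in an affine open subscheme. By
\cite[07M7]{SP} this point lifts to an \'etale $\cO$-algebra $\cO'$ with
$\cO'/f\cO'=\cO/f\cO$. So $G$ is totally isotropic over the local ring of $\cO'$
at the unique maximal ideal containing $f$. Theorem~\ref{geom} applies to this
local ring. Hence, after inverting an element of $\cO'$ which is a unit modulo
$f$, the torsor $P$ is trivial over $\cO'_f$.

By (K5), $P$ and the trivial torsor over $\cO'$ patch to a torsor over $\cO$. It
is generically trivial, hence trivial by (K1). So $P$ is trivial.
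\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The ring $R$ is geometrically regular over $A=\mathbb Z_{(p)}$. Since
$R/\mathfrak m$ is separable over $\mathbb F_p$, the map
\begin{equation}\label{cotangent}
\mathfrak m/(\mathfrak m^2+pR)\longrightarrow\Omega_{R/A}\otimes_RR/\mathfrak m
\end{equation}
is injective. If $R/rR$ has mixed characteristic, then $p,r$ is part of a regular
system of parameters, and we apply Theorem~\ref{thm2} with $x=f=r$.

Otherwise $p\in rR$, so $rR=pR$ because $p\notin\mathfrak m^2$. If $\dim R=1$,
there is nothing to prove. If $\dim R\geq2$, choose $x$ so that $p,x$ is part of
a regular system of parameters, and apply Theorem~\ref{thm2} with the constant
polynomial $F=p$.
\end{proof}

\section{Proof of Theorem \ref{thm3}}
In this section a \emph{motivic space} is a pointed $\Aff^1$-invariant Nisnevich
sheaf of spaces on smooth schemes over the base. Cohomology is Nisnevich
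cohomology. Both are extended to filtered limits of smooth schemes, with affine
transition maps, by taking colimits.

We use the following results of Morel over a perfect field. Over finite fields
they rely also on \cite{HK}.
\begin{itemize}
\item[(M1)] \cite[Lemma 6.1.3]{Mo1}, \cite[Chapters 5, 6]{Mo2}. Let $\cY$ be a
motivic space. If $\cY(E)$ is connected for all finitely generated field
extensions $E$, then the sheaf $\pi_0\cY$ is trivial. The sheaves $\pi_n\cY$ are
strictly $\Aff^1$-invariant for $n\geq2$. If $\pi_1\cY(E)$ is abelian for all
$E$, then $\pi_1\cY$ is abelian and strictly $\Aff^1$-invariant.

\item[(M2)] \cite[Chapter 5]{Mo2}. Let $M$ be a strictly $\Aff^1$-invariant
sheaf. Its Zariski and Nisnevich cohomology on a smooth scheme $W$ are both
computed by the Rost--Schmid complex. In particular, every class in $H^n(W,M)$
comes from a class with support in a closed subset of codimension at least $n$.
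If $D\subset W$ is a smooth principal divisor, there is an exact sequence
$$H^n(W,M)\to H^n(W\setminus D,M)\to H^n(D,M_{-1}),$$
where the contraction $M_{-1}$ is again strictly $\Aff^1$-invariant.
\end{itemize}

\begin{prop}\label{vanishing}
Let $R$ be a local ring of a smooth scheme over a base ring $A_0$. Let
$r_1,\dots,r_t$ be elements of its maximal ideal whose differentials over $A_0$
are linearly independent at the closed point, and put $r=r_1\cdots r_t$.
\begin{itemize}
\item[(a)] Let $A_0$ be a perfect field. Then $H^n(R[1/r],M)=0$ for all $n\geq1$
and all strictly $\Aff^1$-invariant sheaves $M$ over $A_0$.
\item[(b)] Let $A_0=\mathbb Z_{(p)}$, with $p$ not invertible in $R$. Then
$H^n(R[1/pr],M)=0$ for all $n\geq2$ and all strictly $\Aff^1$-invariant sheaves
$M$ over $\mathbb Q$.
\end{itemize}
\end{prop}

\begin{lem}\label{obstruction}
Let $\cY$ be a motivic space over a perfect field, with $\pi_0\cY$ trivial and
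$\pi_1\cY$ abelian. Let $W$ be the spectrum of a localization of a smooth
algebra. If $H^n(W,\pi_n\cY)=0$ for all $n\geq1$, then $\cY(W)$ is connected.
\end{lem}

\begin{proof}
A point of $\cY(W)$ is defined over a smooth affine model $W'$ of $W$. Consider
the fibre sequences of Nisnevich sheaves
$$\tau_{\geq n+1}\cY\to\tau_{\geq n}\cY\to K(\pi_n\cY,n).$$
After shrinking $W'$ finitely many times, they allow us to lift the point to
$\tau_{\geq n}\cY$ with $n>\dim W'$. The Nisnevich homotopy dimension of $W'$ is
at most $\dim W'$, so $(\tau_{\geq n}\cY)(W')$ is connected.
\end{proof}

\begin{proof}[Reducing Theorem \ref{thm3} to Proposition \ref{vanishing}]
The ring $R[1/r_1\cdots r_t]$ is factorial. So every vector bundle over it comes
from a generically trivial $SL_n$-torsor, and it suffices to treat torsors.

Let $A_0$ be the prime field if $R$ contains a field, and $\mathbb Z_{(p)}$
otherwise. If $r_1=p$, remove it from the list of parameters. Let $r$ be the
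product of the remaining ones. The torsor $P$ is then defined over $R[1/r]$ or
over $R[1/pr]$. By the injectivity of \eqref{cotangent} and of its analogue over a
prime field, the remaining parameters have independent differentials. By
Popescu's theorem we may therefore assume that $R$ is as in
Proposition~\ref{vanishing}. By (K1), $P$ is Zariski locally trivial.

Let $\cY$ be the motivic localization of $B_{Nis}G$ over $A_0$. The functor
$H^1_{Nis}(-,G)$ is $\Aff^1$-invariant on smooth affine $A_0$-schemes by
\cite{GL2}. By \cite[Theorem 5.1.3]{AHW1} and \cite[Theorem 2.3.5]{AHW2}, it
follows that $\cY(W)\simeq|B_{Nis}G(W\times\Delta^\bullet)|$ for every such
scheme $W$. Thus
$$\pi_0(\cY(W))=H^1_{Nis}(W,G),\qquad
\pi_1(\cY(W))=\pi_0\,G(W\times\Delta^\bullet).$$
Over a local ring $L$ the group $G(L)$ is generated by root subgroups, so
$\pi_1(\cY(L))$ is trivial. If $L$ is henselian, then $\cY(L)$ is also connected.
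Hence the sheaves $\pi_0\cY$ and $\pi_1\cY$ are trivial.

If $A_0$ is a field, Lemma~\ref{obstruction} and Proposition~\ref{vanishing}(a)
now show that $P$ is trivial. (This case is a direct application of Morel's
theory and may be known to specialists.)

Let $A_0=\mathbb Z_{(p)}$. Apply Lemma~\ref{obstruction} and
Proposition~\ref{vanishing}(b) to the restriction of $\cY$ to smooth
$\mathbb Q$-schemes. They show that $P$ is trivial over $R[1/pr]$. This finishes
the case $r_1=p$.

In the remaining case, let $i\colon\Spec\mathbb F_p\to\Spec A_0$ be the closed
point and put $\cZ=i^!\cY$. This is a motivic space over $\mathbb F_p$. The
localization theorem (\cite[\S3, Theorem 2.21]{MV}, in the pointed form of
\cite[\S5]{Ho}) gives, for every smooth $A_0$-scheme $W$, a fibre sequence
\begin{equation}\label{loc}
\cZ(W_{\mathbb F_p})\to\cY(W)\to\cY(W_{\mathbb Q}).
\end{equation}

Let $E$ be a finitely generated field over $\mathbb F_p$. It is the residue field
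of the henselization $L$ of a smooth $A_0$-scheme at a generic point of its
special fibre. Both $\cY(L)$ and $\cY(L[1/p])$ are simply connected. By
\eqref{loc}, the space $\cZ(E)$ is connected, and its fundamental group is a
quotient of the abelian group $\pi_2(\cY(L[1/p]))$.

By (M1), Lemma~\ref{obstruction} and Proposition~\ref{vanishing}(a), the space
$\cZ((R/pR)[1/r])$ is connected. Since $P$ is trivial over $R[1/pr]$, the
sequence \eqref{loc} shows that its class in $\cY(R[1/r])$ comes from this
connected space. So $P$ is trivial.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanishing}]
The ring $R/r_tR$, with the images of $r_1,\dots,r_{t-1}$, satisfies the same
hypotheses as $R$. By the exact sequence in (M2) and induction on $t$, we may
assume that $t=0$. Then (a) holds because a local scheme has no higher Zariski
cohomology.

For (b), take $A=\mathbb Z_{(p)}$. A given class comes from a class
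$\alpha\in H^n(X_{\mathbb Q},M)$, where $X$ is a smooth affine model of $R$. If
its relative dimension $d$ is at most $1$, then $\alpha=0$ because $n\geq2$. So
let $d\geq2$. Specializing to a closed point, we may assume that $X$ and $R=\cO$
are as in Section~\ref{agreements}.

By (M2), $\alpha$ comes from a class with support in $\Sigma_{\mathbb Q}$, where
$\Sigma\subset X$ is closed, has codimension at least $2$, and has no component
in the special fibre. Apply Proposition~\ref{presentation} with $F=p$ and
$Z=\Sigma$. Then apply Proposition~\ref{line} to the trivial group.

The class $\rho^*\alpha$ comes from a class with support in
$\psi^{-1}(\Sigma_1)$. This subscheme maps isomorphically onto $\Sigma_1$, which
is closed in $\Pro^1_U$ and does not meet $\infty$. By Nisnevich excision we
obtain a class $\beta\in H^n(\Pro^1_{\cO[1/p]},M)$ whose restriction to $0$ is
$\alpha|_{\cO[1/p]}$ and whose restriction to $\infty$ is zero. By
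$\Aff^1$-invariance on the two standard charts, both restrictions are equal to
the restriction of $\beta$ to $1$. Hence $\alpha|_{\cO[1/p]}=0$.
\end{proof}

\begin{thebibliography}{AHW2}

\bibitem[AHW1]{AHW1} A.~Asok, M.~Hoyois, M.~Wendt, \emph{Affine representability
results in $\Aff^1$-homotopy theory, I: vector bundles}, Duke Math. J. 166
(2017).

\bibitem[AHW2]{AHW2} A.~Asok, M.~Hoyois, M.~Wendt, \emph{Affine representability
results in $\Aff^1$-homotopy theory, II: principal bundles and homogeneous
spaces}, Geom. Topol. 22 (2018).

\bibitem[BR]{BR} S.~M.~Bhatwadekar, R.~A.~Rao, \emph{On a question of Quillen},
Trans. Amer. Math. Soc. 279 (1983).

\bibitem[C1]{C1} K.~\v{C}esnavi\v{c}ius, \emph{Grothendieck--Serre in the
quasi-split unramified case}, Forum Math. Pi 10 (2022).

\bibitem[C2]{C2} K.~\v{C}esnavi\v{c}ius, \emph{Problems about torsors over
regular rings}, Acta Math. Vietnam. 47 (2022).

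\bibitem[C3]{C3} K.~\v{C}esnavi\v{c}ius, \emph{Torsors on the complement of a
smooth divisor}, arXiv:2204.08233.

\bibitem[CF]{CF} K.~\v{C}esnavi\v{c}ius, R.~Fedorov, \emph{Unramified
Grothendieck--Serre for isotropic groups}, arXiv:2311.08660.

\bibitem[CTS]{CTS} J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, \emph{Fibr\'es
quadratiques et composantes connexes r\'eelles}, Math. Ann. 244 (1979).

\bibitem[F]{F} R.~Fedorov, \emph{On the purity conjecture of Nisnevich for
torsors under reductive group schemes}, arXiv:2109.10332.

\bibitem[Ga]{Ga} O.~Gabber, \emph{Some theorems on Azumaya algebras}, in: Groupe
de Brauer, Lecture Notes in Math. 844, Springer, 1981.

\bibitem[GL1]{GL1} N.~Guo, F.~Liu, \emph{Grothendieck--Serre for constant
reductive group schemes}, arXiv:2301.12460.

\bibitem[GL2]{GL2} N.~Guo, F.~Liu, \emph{The Bass--Quillen conjecture for torsors
over valuation rings}, arXiv:2503.10163.

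\bibitem[HK]{HK} A.~Hogadi, G.~Kulkarni, \emph{Gabber's presentation lemma for
finite fields}, J. Reine Angew. Math. 759 (2020).

\bibitem[Ho]{Ho} M.~Hoyois, \emph{The six operations in equivariant motivic
homotopy theory}, Adv. Math. 305 (2017).

\bibitem[Ke]{Ke} K.~S.~Kedlaya, \emph{More \'etale covers of affine spaces in
positive characteristic}, J. Algebraic Geom. 14 (2005).

\bibitem[Li]{Li} Y.~Li, \emph{Quillen's local parameter conjecture in dimension
four}, arXiv:2610.13469.

\bibitem[Liu]{Liu} F.~Liu, \emph{The unramified Grothendieck--Serre conjecture},
arXiv:2609.20015.

\bibitem[Mo1]{Mo1} F.~Morel, \emph{The stable $\Aff^1$-connectivity theorems},
K-Theory 35 (2005).

\bibitem[Mo2]{Mo2} F.~Morel, \emph{$\Aff^1$-algebraic topology over a field},
Lecture Notes in Math. 2052, Springer, 2012.

\bibitem[MV]{MV} F.~Morel, V.~Voevodsky, \emph{$\Aff^1$-homotopy theory of
schemes}, Publ. Math. IH\'ES 90 (1999).

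\bibitem[Ni]{Ni} Y.~Nisnevich, \emph{Rationally trivial principal homogeneous
spaces, purity and arithmetic of reductive group schemes over extensions of
two-dimensional regular local rings}, C. R. Acad. Sci. Paris S\'er. I 309 (1989).

\bibitem[Pa]{Pa} I.~Panin, \emph{On Grothendieck--Serre conjecture in mixed
characteristic for $SL_{1,D}$}, arXiv preprint, February 2022.

\bibitem[PSV]{PSV} I.~Panin, A.~Stavrova, N.~Vavilov, \emph{On
Grothendieck--Serre's conjecture concerning principal $G$-bundles over reductive
group schemes: I}, Compos. Math. 151 (2015).

\bibitem[Po]{Po} D.~Popescu, \emph{On a question of Quillen}, Bull. Math. Soc.
Sci. Math. Roumanie 45 (2002).

\bibitem[Qu]{Qu} D.~Quillen, \emph{Projective modules over polynomial rings},
Invent. Math. 36 (1976).

\bibitem[Ra]{Ra} R.~A.~Rao, \emph{On projective $R_{f_1\cdots f_t}$-modules},
Amer. J. Math. 107 (1985).

\bibitem[SP]{SP} The Stacks Project Authors, \emph{The Stacks Project}.

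\end{thebibliography}
\end{document}
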